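\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}
\newtheorem{ex}[equation]{Example}
\newtheoremstyle{quoted}{}{}{\itshape}{}{\bfseries}{.}{ }{\thmname{#1}\thmnote{ #3}}
\theoremstyle{quoted}
\newtheorem{thmn}{Theorem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Ah}{\widehat{\mathbf{A}}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
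\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Otop}{\mathcal{O}^{\mathrm{top}}}
\newcommand{\QZ}{\mathbb{Q}_p/\mathbb{Z}_p}
\newcommand{\Ct}{\widetilde{C}_*}
\newcommand{\sma}{\wedge}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\fib}{fib}

\title[Higher $THH$ of Morava $E$-theory and $TMF$]{Higher $THH$ of Morava $E$-theory and topological modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the tensor $X\otimes E$ of an $E_\infty$-ring spectrum $E$ with a connected space $X$, also known as higher topological Hochschild homology, in two cases: integrally for $E=TMF$, and after $p$-completion for Morava $E$-theory of any height. The second case extends to the spectra that Lurie attaches to versal $p$-divisible groups $\G$. As an $E_\infty$-$E$-algebra, the tensor is a functor of the integral chain complex of $X$. Its $p$-completion depends only on $H_1(X)$ and $H_2(X)$, and is built from the Igusa tower $\Hom(\G,\QZ)$.

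It follows that the $E_\infty$-cotangent complexes of Morava $E$-theory and of $TMF$ over the sphere spectrum are rational. We also extend the Goerss--Hopkins--Miller theorem to maps which lower the height: over a large algebraically closed field, the space of $E_\infty$-maps from height $n$ to height $i$ is an explicit disjoint union of copies of $K(\Z_p^{n-i},2)$.
\end{abstract}

\maketitle

\section{Introduction}

An $E_\infty$-ring spectrum $R$ can be tensored with any space $X$. The circle gives $THH(R)$ \cite{MSV}, tori give iterated $THH$, and spheres of growing dimension approximate the cotangent complex of $R$. There are few $R$ for which all of these tensors are known. Rasekh, Stonek and Valenzuela \cite{RSV}, extending work of Schlichtkrull \cite{Sch} and Stonek \cite{Sto}, determined them for Thom spectra and their localizations. Together with Snaith's theorem, their result gives
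\begin{equation}\label{eq-ku}
X\otimes KU\simeq KU\sma \bS[X\odot K(\Z,2)]
\end{equation}
for connected pointed $X$, where $\odot$ is the tensor of an $E_\infty$-group with a pointed space.

In \cite[\S 7.2]{RSV} they begin to look for analogues of \eqref{eq-ku} at chromatic heights $n\geq 2$. The difficulty is that Snaith's theorem only generalizes $K(n)$-locally, whereas for Morava $E$-theory the unit $E_n\to X\otimes E_n$ is a $K(n)$-equivalence. The whole problem therefore lies at the heights below $n$, and in the way they are glued together.

In this paper we solve it for $E_n$ and for the spectrum $TMF$ of periodic topological modular forms. In place of a Thom spectrum presentation we use the moduli problems that these rings represent. Morava $E$-theory is one of the \emph{Lurie spectra}, the $p$-complete $E_\infty$-rings attached to versal one-dimensional $p$-divisible groups (Definition \ref{def-lurie}), and we treat all of these at once. Our first result says that the tensor depends only on the reduced chain complex $\Ct(X)$.

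\begin{thmn}[\ref{thm-linear}]
Let $E$ be $TMF$, or the value of the sheaf $\Otop$ on an affine scheme \'etale over the moduli stack of elliptic curves. There is a colimit-preserving functor $\Phi$ from $1$-connective $\Z$-modules to $E_\infty$-$E$-algebras such that
\[X\otimes E\simeq \Phi(\Ct(X)),\]
naturally in the connected pointed space $X$. The same holds for every Lurie spectrum $E$ after $p$-completion.
\end{thmn}

In particular, $-\otimes TMF$ is a stable invariant in the sense of Lindenstrauss and Richter \cite{LR}. For general rings this fails, even rationally \cite{DT}.

Next we compute $\Phi$. Let $E$ be a Lurie spectrum with $p$-divisible group $\G$ of height $n$. Homomorphisms $\G[p^k]\to\QZ$ are classified by an affine \'etale scheme $\cH_k$ over $\pi_0E$. Over the locus where the formal group has height $i$, it is a local system with fiber $(\Z/p^k)^{n-i}$, whose trivializations form the Igusa cover of that locus. Let $\cH=\lim_k\cH_k$, and let $\cI_k$ and $\cI_\infty$ be the $p$-complete $E$-algebras which realize $\cH_k$ and $\cH$.

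\begin{thmn}[\ref{thm-padic}]
Let $E$ be a Lurie spectrum and $X$ a connected pointed space. Suppose that $H_1(X)$ and $H_2(X)$ are finitely generated, of ranks $a$ and $b$, and that the $p$-power torsion of $H_1(X)$ is $\Z/p^{k_1}\oplus\dots\oplus\Z/p^{k_r}$. Then there is an equivalence of $E_\infty$-$E$-algebras
\[(X\otimes E)^\wedge_p\simeq\Big((E^{h\cH})^{\sma_E a}\sma_E\cI_\infty^{\sma_E b}\sma_E\cI_{k_1}\sma_E\dots\sma_E\cI_{k_r}\Big)^\wedge_p.\]
\end{thmn}

Here $E^{h\cH}$ is the algebra of group cochains of $\cH$. Its homotopy is a completed exterior algebra, and the theorem determines the homotopy ring of $(X\otimes E)^\wedge_p$. For example,
\[(S^3\otimes E_n)^\wedge_p\simeq E_n,\qquad (S^2\otimes E_n)^\wedge_p\simeq\cI_\infty,\qquad (\mathbb{R}P^2\otimes E_2)^\wedge_2\simeq E_2\times L_{K(1)}E_2,\]
the last at the prime $2$. For $TMF$ the answer is integral (Theorem \ref{thm-tmf}). When $X$ is $2$-connected, it takes the same form as \eqref{eq-ku}:
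\[X\otimes TMF\simeq TMF\sma\bS\big[X\odot(K(\Q,8)\times K(\Q,12))\big].\]
Letting $X$ run through the spheres, we obtain the $E_\infty$-cotangent complex over $\bS$.

\begin{thmn}[\ref{thm-cotangent}]
The cotangent complex of every Lurie spectrum, and in particular of $E_n$, is rational. The cotangent complex of $TMF$ is $\Sigma^{8}TMF_\Q\vee\Sigma^{12}TMF_\Q$.
\end{thmn}

Thus, after $p$-completion alone, $\bS\to E_n$ is $TAQ$-\'etale, although for $n\geq2$ it is not $THH$-\'etale. In Corollary \ref{cor-basechange} we say for which $X$ it satisfies $X$-base change.

Tensors encode the homotopy of spaces of $E_\infty$-maps. The Goerss--Hopkins--Miller theorem \cite{GH} says that the space of maps between two Lubin--Tate spectra of the same height is discrete and algebraic. Our last result describes what happens when the height drops.

\begin{thmn}[\ref{thm-maps}]
Let $E$ be a Lurie spectrum of height $n$. Let $C$ be the Lubin--Tate spectrum of a formal group $\mathbf F$ of height $1\leq i\leq n$ over an uncountable algebraically closed field $\kappa$ of characteristic $p$. Then
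\[\Map(E,C)\simeq\coprod_{(x,\phi)}K(\Z_p^{\,n-i},2),\]
where $x:\pi_0E\to\kappa$ is a ring map and $\phi$ is an isomorphism between $\mathbf F$ and the fiber at $x$ of the formal group of $E$.
\end{thmn}

The proofs rest on two observations. First, an elliptic curve or a $p$-divisible group is an extension of a nil-invariant functor by its formal group, and an orientation makes the formal group rigid. The only thing left to deform is the extension class, which lives in a $\Z$-module. This gives Theorem \ref{thm-linear}. The argument is modeled on the Serre--Tate group structure on deformations of an ordinary abelian variety \cite{Katz}, but it needs no ordinarity. Second, on $p$-complete rings an orientation identifies the loop space of $\G$ with the constant group $\QZ$. Hence the space of maps from a Lurie spectrum to any $p$-complete ring is $2$-truncated, with $\pi_2=\Hom(\G,\QZ)$.

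We depend throughout on Lurie's theory of oriented groups \cite{Ell1,Ell2,Ell3}. The $K(n)$-local triviality mentioned above comes from Rognes' Galois theory \cite{Rog}. Below height $n$, the closest earlier work concerns $X=S^1$. Ausoni and Richter \cite{AR} computed $K(i)_*THH(E(n))$ for Johnson--Wilson spectra, and the fiberwise step of Proposition \ref{prop-flat} is a version of their calculation. Agarwal \cite{Aga} studied $THH(E_2)$. For connective rings, Zha has recently studied the toral tensors of $\F_p$ \cite{Zha1} and determined the chromatic heights of the homotopy fixed points of toral tensors \cite{Zha2}. We know of no earlier computation of $S^2\otimes E$, or of the cotangent complex without chromatic localization, for $TMF$ or for $E_n$ with $n\geq 2$. We do not treat connective $tmf$, nor the fixed points of $E_n$ under infinite groups.

\subsection{Notations and conventions}
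We work with $\infty$-categories. Algebras are $E_\infty$-algebras, and a $\Z$-module is an object of the derived $\infty$-category of $\Z$. We write $\Map(A,C)$ for the space of $E_\infty$-maps and $\Map_A$ for maps of $A$-algebras. If $X$ is pointed, then $X\otimes A$ is an augmented $A$-algebra, and for every $A$-algebra $C$,
\begin{equation}\label{eq-adj}
\Map_A(X\otimes A,C)\simeq\Map_*(X,\Map(A,C)),
\end{equation}
where $\Map(A,C)$ is based at the unit of $C$. In particular $-\otimes A$ sends wedges to smash products over $A$. Following \cite{RSV}, a map $A\to B$ \emph{satisfies $X$-base change} if $(X\otimes A)\sma_AB\to X\otimes B$ is an equivalence.

For an $E_\infty$-group $G$ we put $\bS[G]=\Sigma^\infty_+G$. We write $M(q,j)$ for the cofiber of the degree $q$ map of $S^j$, and $D^{\mathrm{red}}$ for the quotient of $\pi_0D$ by its nilradical. Exterior and divided powers are denoted by $\Lambda^*$ and $\Gamma^*$.

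\section{Oriented groups and their moduli}

In this section we state the results of Lurie that we use, introduce the rings we study, and describe loops in the spaces of maps out of them.

\subsection{Generalities}
Let $C$ be an $E_\infty$-ring. Formal groups, strict elliptic curves and $p$-divisible groups over $C$ form full subcategories of the $\infty$-category of functors from connective $\tau_{\geq0}C$-algebras to connective $\Z$-modules \cite[\S1.5]{Ell1}, \cite[\S1.6, \S2]{Ell2}. Such a functor $\A$ takes discrete values on discrete algebras, and so defines a classical object $\A^\heartsuit$ over $\pi_0C$. For a $C$-algebra $D$ we put $\A(D)=\A(\tau_{\geq0}D)$.

We consider two settings in parallel.
\begin{itemize}
\item In the \emph{elliptic setting}, a \emph{test ring} is any $E_\infty$-ring $C$, a \emph{group} is a strict elliptic curve, and $\cN_C$ is the $\infty$-category of connective $\tau_{\geq0}C$-algebras.
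\item In the \emph{$p$-adic setting}, a test ring is a $p$-complete $E_\infty$-ring $C$, a group is a $p$-divisible group, and $\cN_C$ consists of the truncated connective $\tau_{\geq0}C$-algebras in which $p$ is nilpotent.
\end{itemize}
The following facts hold over any test ring $C$.
\begin{enumerate}[(L1)]
\item Restriction to $\cN_C$ is fully faithful on groups and on formal groups. A group $\A$ has an associated formal group $\Ah$. For $D\in\cN_C$, the space $\Ah(D)$ is the union of the components of $\A(D)$ which map to zero in $\A(D^{\mathrm{red}})$. See \cite[Theorem 2.0.8, \S2.1, \S3.2, \S7.1]{Ell2}.
\item The space of oriented formal groups over $C$ is empty or contractible, since an orientation amounts to an equivalence with the Quillen formal group \cite[\S4.3]{Ell2}. An orientation of a group $\A$ is by definition an orientation of $\Ah$.
\item In the $p$-adic setting, the space of orientations of $\G$ is naturally a union of components of $\Map_\Z(\Sigma\QZ,\G(C))$ \cite[\S2.3, \S2.5]{Ell3}.
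\item Let $\G$ be a $p$-divisible group, and let $M$ be a finite abelian $p$-group with Pontryagin dual $M^\vee$. The functor $D\mapsto\Map_\Z(M,\G(D))$ is corepresented by a finite flat $C$-algebra $\cO_M$. An orientation gives a map $BM^\vee\to\Map_\Z(M,\G(C))$, hence a map $\cO_M\to C^{BM^\vee}$, natural in $M$. If $\pi_0C$ is Noetherian and each $\pi_jC$ is finitely generated over it, this map is completion at the augmentation ideal \cite[\S4.9]{Ell3}.
\end{enumerate}

\subsection{Elliptic spectra and Lurie spectra}
Let $\cM$ be the moduli stack of smooth elliptic curves. Oriented elliptic curves are classified by a nonconnective spectral Deligne--Mumford stack $(\cM,\Otop)$ \cite[\S7.2, \S7.3]{Ell2}, whose ring of global sections is $TMF$. By an \emph{elliptic spectrum} we mean a ring $E_U=\Otop(U)$, where $U$ is an affine scheme \'etale over $\cM$. It is even and weakly periodic, and $\Spec\pi_0E_U=U$.

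Now let $R_0$ be a regular Noetherian $\F_p$-algebra whose Frobenius is finite. We call a $p$-divisible group $\G_0$ over $R_0$, of dimension $1$ and height $n$, \emph{versal} if its Kodaira--Spencer map $\omega_{\G_0}\otimes\omega_{\G_0^\vee}\to\Omega^1_{R_0}$ is an isomorphism. In that case $\Omega^1_{R_0}$ has rank $n-1$. By classical deformation theory \cite{Ill}, the universal deformation ring of $\G_0$ is the $p$-complete, $p$-torsion-free lift of $R_0$.

\begin{thm}[{\cite[Theorems 3.4.1 and 6.0.3]{Ell2}; see also \cite{Dav}}]\label{thm-lurie}
Let $\G_0$ be versal. There is an even, weakly periodic $E_\infty$-ring $E$, with $\pi_0E$ the universal deformation ring of $\G_0$, which has the following property. If $C$ is complete with respect to a finitely generated ideal $\mathfrak a\subseteq\pi_0C$ containing $p$, then $\Map(E,C)$ is the space of oriented $p$-divisible groups $\G'$ over $C$ equipped with a tagging.
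\end{thm}

A \emph{tagging} consists of a ring map $x:R_0\to\pi_0C/\mathfrak b$ and an isomorphism of $x^*\G_0$ with the reduction of $\G'^\heartsuit$ modulo $\mathfrak b$. Here $\mathfrak b$ is a finitely generated ideal with the same radical as $\mathfrak a$, and two taggings are identified if they agree after enlarging $\mathfrak b$. We take $\mathfrak a=(p)$ except in Section \ref{sec-maps}.

\begin{defn}\label{def-lurie}
A \emph{Lurie spectrum of height $n$} is a ring $E$ as in Theorem \ref{thm-lurie}. We denote its oriented $p$-divisible group by $\G$.
\end{defn}

\begin{ex}\label{ex-lurie}
Let $\kappa$ be a perfect field of characteristic $p$. The universal deformation over $\kappa[[u_1,\dots,u_{n-1}]]$ of a formal group of height $n$ defines a versal $p$-divisible group. Its Lurie spectrum is Morava $E$-theory $E_n$, by the uniqueness theorem of \cite{GH}.

If $E_U$ is an elliptic spectrum with elliptic curve $\A$, then $\A^\heartsuit[p^\infty]$ is versal over $\pi_0E_U/p$. The oriented $p$-divisible group $\A[p^\infty]$ gives a map from the corresponding Lurie spectrum to $(E_U)^\wedge_p$. This map is an isomorphism on $\pi_0/p$, hence an equivalence. So $(E_U)^\wedge_p$ is a Lurie spectrum of height $2$. The affine sections of the sheaves of topological automorphic forms \cite{BL} give further examples.
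\end{ex}

\begin{lemma}\label{lem-loops}
Let $E$ be an elliptic spectrum or a Lurie spectrum, with group $\A$, and let $C$ be a test ring under $E$. The $E_1$-group $\Omega\Map(E,C)$ is naturally equivalent to the union of those components of
\[\fib\big(\Aut(\A_C)\to\Aut(\Ah_C)\big)\]
which act as the identity on $\A_C^\heartsuit$.
\end{lemma}
\begin{proof}
By (L2), this fiber is the automorphism group of $\A_C$ as an oriented group. The map from $\Map(E,C)$ to the space of oriented groups over $C$ has discrete fibers. In the $p$-adic setting the fiber is the set of taggings, and in the elliptic setting it is the set of lifts of $\Spec\pi_0C\to\cM$ to $U$. On loop spaces we therefore get the inclusion of the components which fix the given element of this set. The set depends only on $\A_C^\heartsuit$, so it is fixed by every automorphism which is the identity on $\A_C^\heartsuit$. Conversely, a loop in $\Map(E,C)$ becomes constant in the discrete space $\Map(\tau_{\geq0}E,\pi_0C)$, so it acts as the identity on $\A_C^\heartsuit$.
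\end{proof}

To pass from elliptic spectra to $TMF$ we use the base change results of \cite{RSV}, which build on \cite{Mat}.

\begin{lemma}\label{lem-descent}
For every connected pointed $X$, the maps $TMF\to E_U$ satisfy $X$-base change, and $X\otimes TMF\simeq\lim_UX\otimes E_U$.
\end{lemma}
\begin{proof}
Let $m$ be $3$ or $4$, and put $E_U(m)=E_U\sma_{TMF}TMF(m)$. \'Etale maps satisfy $X$-base change \cite[\S7.1]{RSV}, and so does the Galois extension $TMF[1/m]\to TMF(m)$ \cite[\S7.3]{RSV}. Hence so does the composite
\[TMF\to TMF[1/m]\to TMF(m)\to E_U(m).\]
The map $E_U\to E_U(m)$ is \'etale, so $(X\otimes TMF)\sma_{TMF}E_U\to X\otimes E_U$ becomes an equivalence after extending scalars to $E_U(m)$. The product $E_U(3)\times E_U(4)$ is faithfully flat over $E_U$, which proves the first claim. The second follows because $V\mapsto(V\sma_{TMF}E_U)_U$ is an equivalence from $TMF$-modules to quasi-coherent $\Otop$-modules \cite{MM}.
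\end{proof}

\section{Tensors and chain complexes}

We now show that the components of $\Map(E,C)$ are $\Z$-modules, naturally in $C$. By \eqref{eq-adj}, this makes $X\otimes E$ a functor of the chains on $X$.

Let $\A$ be a group over a test ring $C$. In the stable $\infty$-category of functors from $\cN_C$ to $\Z$-modules, form the cofiber sequence
\begin{equation}\label{eq-ext}
\Ah\xrightarrow{\ \iota\ }\A\xrightarrow{\ \pi\ }Q.
\end{equation}
By (L1), $Q(D)$ is a discrete abelian group, namely the image of $\pi_0\A(D)$ in $\A(D^{\mathrm{red}})$. For an elliptic curve, $Q$ is its de Rham space. The sequence \eqref{eq-ext} is compatible with change of $C$.

\begin{prop}\label{prop-J}
Let $E$ be an elliptic spectrum or a Lurie spectrum, and let $C$ be a test ring under $E$. There is a connective $\Z$-module $J(C)$ such that the base point component of $\Map(E,C)$ is equivalent to $\Omega^\infty\Sigma J(C)$. Both $J(C)$ and the equivalence are natural in $C$, and natural in $U$ when $E=E_U$.

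Explicitly, $J(C)$ is the union of the components of $\Map(Q_C,\Ah_C)$ consisting of those $\alpha$ for which $\iota\alpha\pi$ is zero on $\A_C^\heartsuit$.
\end{prop}
\begin{proof}
We omit the subscript $C$. By (L1), we may compute automorphisms of $\A$ and $\Ah$ among functors on $\cN_C$. The map $\iota$ is objectwise an inclusion of components, and every automorphism of $\A$ preserves these components, by naturality for $D\to D^{\mathrm{red}}$. Hence $\Aut(\A)$ is also the automorphism group of the cofiber sequence \eqref{eq-ext}. Consider the $E_1$-group
\[K=\fib\big(\Aut(\A)\to\Aut(\Ah)\times\Aut(Q)\big).\]

The space of cofiber sequences with prescribed ends $\Ah$ and $Q$ is $\Map(Q,\Sigma\Ah)$, and $K$ is its loop space at the point \eqref{eq-ext}. Translating that point to zero identifies $K$, as an $E_1$-group, with $\Map(Q,\Ah)$ under addition. With the appropriate sign convention, $\alpha$ corresponds to the automorphism $\mathrm{id}+\iota\alpha\pi$. So $K$ underlies a connective $\Z$-module.

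Since $Q$ takes discrete values, $\Aut(Q)$ is discrete. Therefore $K$ is a union of components of $\fib(\Aut(\A)\to\Aut(\Ah))$. An automorphism which is the identity on $\A^\heartsuit$ is the identity on each $\A(D^{\mathrm{red}})$, hence on $Q$. By Lemma \ref{lem-loops}, $\Omega\Map(E,C)$ is thus the subgroup of $K$ formed by the components described in the statement. They define a connective $\Z$-module $J(C)$, and delooping gives the result. Every step is functorial in the pair consisting of $C$ and its oriented group, which gives the naturality.
\end{proof}

\begin{thm}\label{thm-linear}
Let $E$ be $TMF$ or an elliptic spectrum. There is a colimit-preserving functor $\Phi$ from $1$-connective $\Z$-modules to $E$-algebras such that $X\otimes E\simeq\Phi(\Ct(X))$, naturally in the connected pointed space $X$. If $E$ is a Lurie spectrum, the same holds for $(X\otimes E)^\wedge_p$ in the $\infty$-category of $p$-complete $E$-algebras.
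\end{thm}
\begin{proof}
Suppose first that $E$ is an elliptic spectrum or a Lurie spectrum. As $X$ is connected, \eqref{eq-adj} and Proposition \ref{prop-J} give
\begin{equation}\label{eq-chains}
\Map_E(X\otimes E,C)\simeq\Map_\Z(\Ct(X),\Sigma J(C))
\end{equation}
for all test rings $C$ under $E$. Every $1$-connective $\Z$-module $V$ is equivalent to the reduced chains on a wedge of Moore spaces. So $C\mapsto\Map_\Z(V,\Sigma J(C))$ is corepresentable, and we let $\Phi(V)$ be the corepresenting object. By the Yoneda lemma, $\Phi$ is a colimit-preserving functor with the required property.

For $TMF$, the functors $\Phi_U$ attached to the $E_U$ are natural in $U$. By Lemma \ref{lem-descent}, $U\mapsto\Phi_U(V)$ is a quasi-coherent sheaf of algebras for each $V$. Put $\Phi(V)=\lim_U\Phi_U(V)$. This preserves colimits by \cite{MM}, and $\Phi(\Ct(X))\simeq X\otimes TMF$ by Lemma \ref{lem-descent}.
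\end{proof}

\section{The Igusa tower}

In this section $E$ is a Lurie spectrum and $R=\pi_0E$. We compute the loop space of $\G$, and deduce the $p$-completed tensors of $E$ with Moore spaces and with spheres of dimension at least $2$.

\subsection{Loops in an oriented \texorpdfstring{$p$}{p}-divisible group}
For an abelian group $A$, let $\underline A(D)$ be the group of locally constant functions $\Spec\pi_0D\to A$. The next lemma is an Eilenberg--Moore theorem. Its $K(n)$-local form is in \cite[\S5.4]{HL}, and the unipotence argument is of the kind used in \cite{MNN}.

\begin{lemma}\label{lem-em}
For $p$-complete $E$-algebras $D$, the orientation induces a natural equivalence of abelian group objects in spaces $\underline{\QZ}(D)\simeq\Omega\G(D)$. In particular, $\G(D)$ is $1$-truncated.
\end{lemma}
\begin{proof}
Let $M$ be a finite abelian $p$-group and $A=M^\vee$. The functor $\Omega\Map_\Z(M,\G(-))$ is corepresented by $E\sma_{\cO_M}E$, and $\underline A$ is corepresented by $E^A$. By (L4) there are maps
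\begin{equation}\label{eq-em}
E\sma_{\cO_M}E\to E\sma_{E^{BA}}E\to E^A,
\end{equation}
natural in $M$. It suffices to show that the composite is an equivalence modulo $p$. The lemma then follows by taking $M=\Z/p^k$ and passing to the colimit, and additivity follows from naturality in $M$. The source and target of the composite send direct sums to smash products, so we may assume that $A$ is cyclic, with generator $g$.

By (L4), $E^{BA}$ is the completion of $\cO_M$ at its augmentation ideal. Since $\pi_0\cO_M$ is Noetherian, $E^{BA}\sma_{\cO_M}E\simeq E$. So the first map in \eqref{eq-em} is an equivalence.

For an $E$-module $V$ with an action of $A$, consider the map $E\sma_{E^{BA}}V^{hA}\to V$. It is an equivalence for all $V$ in the thick subcategory $\mathcal U$ generated by $E$ with the trivial action. For $V=E^A$ it is the second map in \eqref{eq-em}, so it is enough to show that $E^A/p\in\mathcal U$.

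Let $A$ act freely on $S^1$ by rotations. Since $E$ is complex orientable, $E^{S^1}$ is the cofiber of an Euler class $\Sigma^{-2}E\to E$, so it lies in $\mathcal U$. It is also the fiber of $g-1:E^A\to E^A$. A power of $g-1$ lies in $p^2\Z[A]$, so $g-1$ is a nilpotent endomorphism of $E^A/p$. Hence $E^A/p$ is a retract of the fiber of a power of $g-1$ on $E^A/p$. That fiber is an iterated extension of copies of $E^{S^1}/p$, so it lies in $\mathcal U$.
\end{proof}

\subsection{Spheres and Moore spaces}
For a discrete $R$-algebra $S$, put
\[\cH_k(S)=\Hom_S(\G^\heartsuit[p^k]_S,\QZ),\qquad\cH(S)=\lim_k\cH_k(S)=\Hom_S(\G^\heartsuit_S,\QZ).\]
A point of $\cH_k$ is a family of $p^k$ idempotents in a finite projective algebra, subject to finitely many equations. So $\cH_k$ is an affine $R$-scheme of finite presentation. It is \'etale, because idempotents lift uniquely along nilpotent ideals. At a geometric point of characteristic $p$ where the formal group has height $i$, its fiber is $(\Z/p^k)^{n-i}$.

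\begin{defn}
Let $\cI_k$ be the $p$-completion of the \'etale $E$-algebra with $\pi_0=\cO(\cH_k)$, and let $\cI_\infty$ be the $p$-completion of $\operatorname{colim}_k\cI_k$.
\end{defn}

By \cite[\S7.5]{HA}, on $p$-complete $E$-algebras $C$ they corepresent the sets $\cH_k(\pi_0C)$ and $\cH(\pi_0C)$.

\begin{prop}\label{prop-pi2}
Let $C$ be a $p$-complete $E$-algebra. Naturally in $C$:
\begin{enumerate}
\item $J(C)$ is $1$-truncated, and $\pi_1J(C)\cong\cH(\pi_0C)$;
\item $\Map_\Z(\Z/p^k,J(C))\simeq\cH_k(\pi_0C)$;
\item $\Map_\Z(\Z/q,J(C))$ is contractible if $q$ is prime to $p$.
\end{enumerate}
\end{prop}
\begin{proof}
Write $\G$ for $\G_C$. By Lemma \ref{lem-em},
\[P:=\Map_\Z(\Sigma\QZ,\G(C))\simeq\Hom\big(\QZ,\underline{\QZ}(C)\big)\]
is a discrete torsion-free group. By (L3), the orientation is an element $e\in P$, and the oriented automorphisms of $\G$ form the components of $\Aut(\G)$ which fix $e$. By Lemma \ref{lem-loops} and the proof of Proposition \ref{prop-J}, the $\Z$-linear map
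\[J(C)\to\End(\G),\qquad\alpha\mapsto\iota\alpha\pi,\]
is therefore an inclusion of components. Its image consists of the $\beta$ with $\beta^\heartsuit=0$ and $\beta_*e=0$. Indeed, $\mathrm{id}+\beta$ is an automorphism as soon as $\beta^\heartsuit=0$, by flatness of the $\cO_M$.

The groups $\End(\G^\heartsuit)$ and $P$ are torsion-free, so this image contains every torsion element of $\pi_0\End(\G)$. We may thus replace $J(C)$ by $\End(\G)$ in all three statements. Statement (3) is now clear, as $q$ acts invertibly on $\G$.

The functor $\G$ and its finite powers are filtered colimits of functors corepresented by finite flat $C$-algebras. Hence $\End(\G)$ can be computed after restricting to finite flat $C$-algebras. These are $p$-complete, so Lemma \ref{lem-em} applies to them. The restriction of $\G$ is a filtered colimit of $1$-truncated sheaves for the finite flat topology, so it is a sheaf. We work in sheaves of connective $\Z$-modules on this site. There $\Omega\G\simeq\underline{\QZ}$, so
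\[\Omega\End(\G)\simeq\Map(\G,\underline{\QZ})\simeq\lim_k\Map(\G[p^k],\underline{\QZ}).\]
The sheaf $\underline{\QZ}$ is discrete and depends only on $\pi_0$, and $\G[p^k]$ is representable. So $\Map(\G[p^k],\underline{\QZ})$ is the set $\cH_k(\pi_0C)$. This proves (1).

Multiplication by $p^k$ on $\G$ is locally surjective, so its cofiber in sheaves is $\Sigma\G[p^k]$. The fiber of $p^k$ on the space $\End(\G)$ is therefore
\[\Map(\Sigma\G[p^k],\G)\simeq\Map(\G[p^k],\underline{\QZ})\simeq\cH_k(\pi_0C),\]
which proves (2).
\end{proof}

\begin{cor}\label{cor-cells}
There are equivalences of $E$-algebras
\[(S^2\otimes E)^\wedge_p\simeq\cI_\infty,\qquad(M(p^k,1)\otimes E)^\wedge_p\simeq\cI_k.\]
Moreover, $(Y\otimes E)^\wedge_p\simeq E$ if $Y$ is $M(q,1)$ with $q$ prime to $p$, or $M(q,2)$ with $q\geq1$, or a connected space with $H_1(Y)=H_2(Y)=0$.
\end{cor}
\begin{proof}
Combine \eqref{eq-chains} with Proposition \ref{prop-pi2}. For $M(q,2)$, use that $\cH(\pi_0C)$ is torsion-free. In the last case, $\Ct(Y)$ is $3$-connective and $\Sigma J(C)$ is $2$-truncated.
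\end{proof}

\section{The circle}

It remains to understand $THH(E)=S^1\otimes E$. In this section $E$ is an elliptic spectrum or a Lurie spectrum, and $R=\pi_0E$. We put $n=2$ in the elliptic case. We first compute the homotopy of $THH(E)$, without completing, and then identify its $p$-completion as an $E_\infty$-ring.

We need the following facts on the height stratification. The ring $R$ is regular and torsion-free. Let $x$ be a geometric point of $\Spec R/p$ at which the formal group has height $i$. Every first-order deformation of the formal group at $x$ extends to the $p$-divisible group, so by versality it is induced by a derivation of $R/p$. By Lubin--Tate theory, it follows that $dv_1,\dots,dv_{i-1}$ are linearly independent at $x$. Hence the stratum $Z_i\subseteq\Spec R/p$ of height exactly $i$ is regular, and $\Omega^1_{Z_i}$ has rank $n-i$.

It also follows that $E$ is Landweber exact. So $E_0E$ is flat over $R$, and it classifies isomorphisms between the two pullbacks of the formal group to $R\otimes R$. Let $I$ be the kernel of the multiplication $E_0E\to R$, and put $N=I/I^2$.

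\begin{prop}\label{prop-flat}
The $R$-module $N$ is flat, and its fiber at a point of $Z_i$ has dimension $n-i$. There is an isomorphism of $E_*$-algebras
\[\pi_*THH(E)\cong E_*\otimes_R\Lambda^*_RN,\]
with $N$ in degree $1$. The ring $\pi_*(S^2\otimes E)$ is even and flat over $E_*$. It has an exhaustive increasing filtration with associated graded $E_*\otimes_R\Gamma^*_RN$, with $N$ in degree $2$.
\end{prop}
\begin{proof}
Write $\mathbb L$ for the algebraic cotangent complex, and let $K=R\otimes_{E_0E}\mathbb L_{E_0E/R}$, with the tensor product derived. Then $\mathbb L_{R/E_0E}\simeq\Sigma K$ and $H_0K=N$. Let $x:R\to\kappa$ be a geometric point. By flatness, the derived fiber of $K$ at $x$ is a fiber of the cotangent complex of $B=\kappa\otimes_RE_0E$ over $\kappa$.

If $\kappa$ has characteristic $0$, then $\Spec B$ is a $\mathbb G_m$-torsor over $\Spec(\kappa\otimes_\Q R_\Q)$. If $x$ lies on $Z_i$, then $\Spec B$ is pro-\'etale over $\Spec\kappa\times_{\F_p}Z_i$, by Lazard's theorem on isomorphisms of formal groups of height $i$. A regular Noetherian algebra over a prime field is ind-smooth, so its cotangent complex is a flat module. In both cases the derived fiber of $K$ is thus concentrated in degree $0$, and in the second case it has dimension $n-i$.

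We claim that $H_j(K\otimes_RR/\mathfrak p)=0$ for all $j>0$ and all primes $\mathfrak p$. If not, take $\mathfrak p$ maximal among the counterexamples. For $s\notin\mathfrak p$, the module $R/(\mathfrak p,s)$ is filtered by quotients of $R$ by larger primes. So $s$ acts bijectively on $H_j(K\otimes_RR/\mathfrak p)$ for $j>0$. This group is then the homology of the fiber of $K$ at $\mathfrak p$, which is zero, a contradiction. As $K$ is connective, the claim shows that $K\simeq N$ is a flat module.

Quillen's fundamental spectral sequence \cite{Qui} now gives $\Tor^{E_0E}_*(R,R)\cong\Lambda^*N$. The K\"unneth spectral sequence for $THH(E)\simeq E\sma_{E\sma E}E$ thus has $E^2$-term $E_*\otimes\Lambda^*N$. It is generated as an algebra by filtrations $0$ and $1$, so it collapses. In particular $\pi_*THH(E)$ is flat, hence torsion-free, and its odd classes square to zero. The augmentation splits off filtration $0$, which lifts $N$ to $\pi_1THH(E)$. The resulting map $E_*\otimes\Lambda^*N\to\pi_*THH(E)$ is an isomorphism on associated graded objects, hence an isomorphism.

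Finally, the K\"unneth spectral sequence for $S^2\otimes E\simeq E\sma_{THH(E)}E$ has $E^2$-term $E_*\otimes\Gamma^*N$. This is concentrated in even total degrees, so it also collapses.
\end{proof}

\begin{rmk}
The module $N$ is explicit. Choose a complex orientation, with logarithm $\sum m_kt^{k+1}$. Being torsion-free, $E_*\otimes N$ embeds in the K\"ahler differentials of the graded ring $E_*\otimes\Q$. It is generated by the $dr$ with $r\in E_*$ and by the coefficients $b_k$ of the universal strict isomorphism. Modulo the square of the augmentation ideal we have
\[\textstyle\sum dm_k\,t^{k+1}=\pm\log'(t)\sum b_kt^{k+1},\]
and $\log'(t)$ is a unit of $E_*[[t]]$. So $E_*\otimes N$ is the submodule generated by the $dr$ and the $dm_k$.
\end{rmk}

Now let $E$ be a Lurie spectrum. The simplicial bar construction of the group $\cH$ is corepresented by a cosimplicial $p$-complete $E$-algebra. We define $E^{h\cH}$ to be its totalization:
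\[E^{h\cH}=\Tot\big((\cI_\infty^{\sma_E\bullet})^\wedge_p\big).\]

\begin{prop}\label{prop-thh}
If $E$ is a Lurie spectrum, then $THH(E)^\wedge_p\simeq E^{h\cH}$ as $E$-algebras. Moreover, $N/p$ is the module of homomorphisms $\cH\to\mathbb G_a$ over $R/p$.
\end{prop}
\begin{proof}
Let $T=THH(E)$, and let $B^\bullet=E^{\sma_T(\bullet+1)}$ be the \v Cech nerve of the augmentation $T\to E$. On $p$-complete $E$-algebras $C$, it corepresents the \v Cech nerve of $*\to\Omega\Map(E,C)$. This is the bar construction of $\Omega^2\Map(E,C)\simeq\cH(\pi_0C)$. So $\Tot(B^\bullet)^\wedge_p\simeq E^{h\cH}$, and we must show that $T/p\to\Tot(B^\bullet/p)$ is an equivalence.

The Whitehead towers of $T$ and $E$ induce K\"unneth filtrations on the $\pi_*B^s$ which are compatible with the cosimplicial structure. The associated graded is the cobar complex of the coalgebra $E_*\otimes\Gamma^*N$. Its cohomology is $E_*\otimes\Lambda^sN$ in cohomological degree $s$, and this lies in filtration $s$. In the spectral sequence of the filtered complex, differentials raise the degree and lower the filtration, so they vanish. Thus the descent spectral sequence of $B^\bullet$ has
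\[E_2^{s,*}\cong E_*\otimes\Lambda^sN,\]
an exterior algebra generated by the line $s=1$.

An element of $N\subseteq\pi_1T$ lies in the augmentation ideal. It is detected on the line $s=1$ by its suspension in $\pi_2(E\sma_TE)$, which is the corresponding element of $\Gamma^1N$. By multiplicativity, $E_*\otimes\Lambda^sN\subseteq\pi_*T$ is detected isomorphically by $E_2^{s,*}$. In particular the spectral sequence collapses.

All the modules involved are flat, so the spectral sequence of $B^\bullet/p$ is the reduction of this one modulo $p$. For $s\geq n$ the module $\Lambda^sN/p$ is flat over $R/p$ with all fibers zero, so it vanishes. The spectral sequence therefore converges strongly, and $\pi_*(T/p)\to\pi_*\Tot(B^\bullet/p)$ is an isomorphism. The last assertion is the identification of the line $s=1$ with the primitives of $\cO(\cH)/p$.
\end{proof}

\section{Tensors with arbitrary spaces}

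We now put the pieces together, first for Lurie spectra and then for $TMF$, and deduce the results on cotangent complexes and base change.

Let $X$ be a connected pointed space such that $H_1(X)$ and $H_2(X)$ are finitely generated, of ranks $a$ and $b$. A $\Z$-module is the sum of its shifted homology groups. So $\Ct(X)\simeq\Ct(W)$ for a space of the form
\begin{equation}\label{eq-wedge}
W=\bigvee^aS^1\ \vee\ \bigvee^bS^2\ \vee\ \bigvee_jM(q_j,1)\ \vee\ \bigvee_lM(q'_l,2)\ \vee\ Y.
\end{equation}
Here the $q_j$ are prime powers with $\bigoplus_j\Z/q_j$ the torsion subgroup of $H_1(X)$. The space $Y$ is $2$-connected and has the homology of $X$ in degrees at least $3$.

\subsection{Lurie spectra}

\begin{thm}\label{thm-padic}
Let $E$ be a Lurie spectrum, and let $p^{k_1},\dots,p^{k_r}$ be those $q_j$ which are powers of $p$. There is an equivalence of $E$-algebras
\[(X\otimes E)^\wedge_p\simeq\Big((E^{h\cH})^{\sma_E a}\sma_E\cI_\infty^{\sma_E b}\sma_E\cI_{k_1}\sma_E\dots\sma_E\cI_{k_r}\Big)^\wedge_p.\]
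Its homotopy ring is the degreewise $p$-completion of
\[E_*\otimes_R\Lambda^*_R(N^{\oplus a})\otimes_R\cO\big(\cH^b\times_R\cH_{k_1}\times_R\dots\times_R\cH_{k_r}\big),\]
where $N$ is in degree $1$ and the last factor is in degree $0$.
\end{thm}
\begin{proof}
By Theorem \ref{thm-linear} we may replace $X$ by $W$. The wedge summands are computed in Corollary \ref{cor-cells} and Proposition \ref{prop-thh}. Each factor is the $p$-completion of an $E$-algebra with flat homotopy: either $THH(E)$, by Proposition \ref{prop-flat}, or an ind-\'etale algebra. The K\"unneth isomorphism gives the homotopy ring.
\end{proof}

\begin{ex}
For the torus $(S^1)^m$ we have $a=m$, $b=\binom m2$ and $r=0$. This computes the $p$-completed $m$-fold iterated $THH$ of $E_n$ for all $m$, $n$ and $p$. For $X=B\Z/p^k$ the tensor is the $p$-completed \'etale algebra $\cI_k$. If $n=1$, then $\cH$ is trivial modulo $p$ and the tensor is $E$, in agreement with \eqref{eq-ku}.
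\end{ex}

\begin{cor}\label{cor-basechange}
Let $E$ be a nonzero Lurie spectrum of height $n\geq2$, and let $X$ be as above. The unit $\bS\to E$ satisfies $X$-base change after $p$-completion if and only if $H_1(X;\F_p)=0$ and $H_2(X)$ is finite.
\end{cor}
\begin{proof}
The condition says that $a=b=r=0$. The stratum $Z_1$ is nonempty, and over it the fibers of $N$, $\cH$ and $\cH_k$ are nontrivial. So the ring in Theorem \ref{thm-padic} is $E_*$ exactly in this case.
\end{proof}

\subsection{Topological modular forms}
Let $\mathrm{Ig}(p^j)$ be the stack of elliptic curves $A$ in characteristic $p$ equipped with a surjection $A[p^j]\to\Z/p^j$. This is the Igusa curve, a finite \'etale cover of the ordinary locus. Let $TMF^{\mathrm{Ig}(p^j)}$ be the ring of sections of $(\Otop)^\wedge_p$ over it. Put $G=K(\Q,8)\times K(\Q,12)$.

\begin{thm}\label{thm-tmf}
With the notation of \eqref{eq-wedge}, the $TMF$-algebra $X\otimes TMF$ is the smash product over $TMF$ of the following algebras.
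\begin{enumerate}
\item $a$ copies of $S^1\otimes TMF$ and $b$ copies of $S^2\otimes TMF$. These are the global sections of the sheaves $U\mapsto S^1\otimes E_U$ and $U\mapsto S^2\otimes E_U$, whose homotopy is given by Proposition \ref{prop-flat}.
\item For each $q_j=p^k$, the algebra $M(p^k,1)\otimes TMF$. It agrees with $TMF$ after inverting $p$, and its $p$-completion is
\[TMF^\wedge_p\times TMF^{\mathrm{Ig}(p)}\times\dots\times TMF^{\mathrm{Ig}(p^k)}.\]
\item The algebra $TMF\sma\bS[Y\odot G]$.
\end{enumerate}
\end{thm}
\begin{proof}
By Theorem \ref{thm-linear} we may replace $X$ by $W$ and treat the wedge summands separately. Item (1) is Lemma \ref{lem-descent}.

The algebra $H\Q\sma\bS[G]$ is free over $H\Q$ on classes of degrees $8$ and $12$, and $\pi_*TMF_\Q=\Q[c_4,c_6,\Delta^{-1}]$. So $TMF_\Q$ is obtained from $H\Q\sma\bS[G]$ by inverting a homotopy class. By the formula for localized Thom spectra \cite[\S7.2]{RSV},
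\begin{equation}\label{eq-rational}
(Z\otimes TMF)_\Q\simeq TMF_\Q\sma\bS[Z\odot G],
\end{equation}
naturally in the connected pointed space $Z$. In particular, the augmentation ideal of $M(q,j)\otimes TMF$ is rationally trivial.

For each prime $p$, Lemma \ref{lem-descent} gives
\[(Z\otimes TMF)^\wedge_p\simeq\lim_U\big(Z\otimes(E_U)^\wedge_p\big)^\wedge_p.\]
By Example \ref{ex-lurie}, Corollary \ref{cor-cells} computes the terms of this limit, naturally in $U$. For $Z=M(q,2)$, the augmentation ideal vanishes rationally and after completion at each prime, so it is zero.

For $Z=M(p^k,1)$, the augmentation ideal vanishes rationally and after completion at every prime other than $p$. The $p$-completion of $Z\otimes TMF$ is the ring of sections of $(\Otop)^\wedge_p$ over $\cH_k$. Sorting homomorphisms $A[p^k]\to\QZ$ by their order decomposes $\cH_k$ modulo $p$ into the zero section and the curves $\mathrm{Ig}(p^j)$ for $1\leq j\leq k$. This proves (2).

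For $Z=Y$, the augmentation ideal vanishes modulo every prime, so it is rational. The same is true of the augmentation ideal of $TMF\sma\bS[Y\odot G]$, because $Y\odot G$ is a connected rational space. An augmented $TMF$-algebra $B$ with rational augmentation ideal is the pullback of $TMF\to TMF_\Q\leftarrow B_\Q$. So (3) follows from \eqref{eq-rational}.
\end{proof}

\begin{ex}
At the prime $2$, the curve $\mathrm{Ig}(2)$ is the ordinary locus, so
\[(\mathbb RP^2\otimes TMF)^\wedge_2\simeq TMF^\wedge_2\times L_{K(1)}TMF.\]
For the $3$-sphere we get an equivalence of $TMF$-modules
\[S^3\otimes TMF\simeq TMF\vee\Sigma^{11}TMF_\Q\vee\Sigma^{15}TMF_\Q\vee\Sigma^{26}TMF_\Q.\]
\end{ex}

\begin{thm}\label{thm-cotangent}
If $E$ is a Lurie spectrum, then its $E_\infty$-cotangent complex $L_E$ over $\bS$ is rational. There is an equivalence of $TMF$-modules
\[L_{TMF}\simeq\Sigma^8TMF_\Q\vee\Sigma^{12}TMF_\Q.\]
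\end{thm}
\begin{proof}
For any $E_\infty$-ring $A$, the module $L_A$ is the colimit over $m$ of $\Sigma^{-m}\fib(S^m\otimes A\to A)$ \cite{BM}. For a Lurie spectrum, these fibers vanish modulo $p$ when $m\geq3$, by Corollary \ref{cor-cells}. They are also $p$-local, so they are rational. For $TMF$, they are rational when $m\geq3$ by Theorem \ref{thm-tmf}. Hence $L_{TMF}\simeq L_{TMF_\Q}$, which is free over $TMF_\Q$ on $dc_4$ and $dc_6$.
\end{proof}

\begin{rmk}
Let $H$ be a finite subgroup of the extended Morava stabilizer group. The faithful Galois extension $E_n^{hH}\to E_n$ satisfies $X$-base change for connected $X$, and $X\otimes E_n^{hH}\simeq(X\otimes E_n)^{hH}$ \cite[\S7.3]{RSV}. It follows that the cotangent complex of $E_n^{hH}$ is rational as well.
\end{rmk}

\section{Maps which lower the height}\label{sec-maps}

Proposition \ref{prop-pi2} shows that every component of $\Map(E,C)$ is $2$-truncated when $E$ is a Lurie spectrum and $C$ is $p$-complete. In this section we determine the whole space for an algebraically closed Lubin--Tate target.

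Fix an uncountable algebraically closed field $\kappa$ of characteristic $p$ and a formal group $\mathbf F$ over $\kappa$ of height $i\geq1$. Let $C$ be its Lubin--Tate spectrum, and let $\mathfrak m\subseteq\pi_0C$ be the maximal ideal. We use the chromatic Nullstellensatz of Burklund, Schlank and Yuan \cite[\S6]{BSY} in the following form: every nonzero $\omega_1$-compact $K(i)$-local $C$-algebra admits a $C$-algebra map to $C$.

\begin{lemma}\label{lem-point}
Let $P$ be an even $C$-algebra. Suppose that $\pi_0P$ is flat over $\pi_0C$, and that $\pi_0P/\mathfrak m$ is nonzero and of at most countable dimension. Then there is a $C$-algebra map $P\to C$.
\end{lemma}
\begin{proof}
Lifting a basis of $\pi_0P/\mathfrak m$ shows that $L_{K(i)}P$ is the $K(i)$-localization of a nonempty countable wedge of copies of $C$. So it is nonzero, and $\omega_1$-compact as a $K(i)$-local module. Its bar resolution presents it as a countable colimit of free algebras on $\omega_1$-compact modules. Hence it is also $\omega_1$-compact as an algebra, and the Nullstellensatz applies.
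\end{proof}

\begin{thm}\label{thm-maps}
Let $E$ be a Lurie spectrum of height $n\geq i$. Reduction modulo $\mathfrak m$ is a bijection from $\pi_0\Map(E,C)$ to the set of pairs $(x,\phi)$, where $x:\pi_0E\to\kappa$ is a ring map and $\phi$ is an isomorphism between $\mathbf F$ and the fiber at $x$ of the formal group of $E$. Each component of $\Map(E,C)$ is a $K(\Z_p^{\,n-i},2)$.
\end{thm}
\begin{proof}
We apply Theorem \ref{thm-lurie} with $\mathfrak a=\mathfrak m$. A map $E\to C$ is then an oriented $p$-divisible group $\G'$ over $C$, together with a map $x:R_0\to\kappa$ and an isomorphism $x^*\G_0\cong\G'_\kappa$.

Let $\G^Q$ be the Quillen $p$-divisible group of $C$. Given $(x,\phi)$, the group $x^*\G_0$ splits uniquely as the sum of its identity component and a constant group $V\cong(\QZ)^{n-i}$. The oriented group $\G^Q\oplus V$, with the tagging given by $\phi$ and this splitting, realizes $(x,\phi)$. This proves surjectivity.

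Now let $\G'$ be any tagged oriented group with invariants $(x,\phi)$. Since $C$ is $K(i)$-local, the orientation gives an exact sequence $0\to\G^Q\to\G'\to\G''\to0$ with $\G''$ \'etale \cite[\S2.5]{Ell3}. The ring $\pi_0C$ is strictly henselian, so the tagging identifies $\G''$ with $V$. A splitting over a $C$-algebra $D$ is a lift of $V\to\G''(D)$ to $\G'(D)$. The lifts defined on $V[p^k]$ are corepresented by a finite faithfully flat $C$-algebra. So splittings are corepresented by a sequential colimit of such algebras, and by Lemma \ref{lem-point} there is a splitting over $C$. Modulo $\mathfrak m$ it is the unique splitting. Hence $\G'\simeq\G^Q\oplus V$, compatibly with orientations and taggings. This proves injectivity.

Fix a map $E\to C$. By Propositions \ref{prop-J} and \ref{prop-pi2}, its component is $2$-truncated, and its $\pi_2$ is $\cH(\pi_0C)\cong\Hom(V,\QZ)\cong\Z_p^{n-i}$. It remains to show that the component is simply connected.

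Let $T_C=C\sma_ETHH(E)$. A loop in $\Map(E,C)$ is a $C$-algebra map $\gamma:T_C\to C$. Its null-homotopies are the $C$-algebra maps from $P=C\sma_{T_C}C$ to $C$, where the smash product is formed using $\gamma$ and the augmentation. By Proposition \ref{prop-flat}, $\pi_*T_C\cong C_*\otimes_R\Lambda^*N$. Both maps send $N$ to zero, because $C$ is even. The K\"unneth spectral sequence shows that $\pi_*P$ is even and flat over $C_*$, with associated graded $C_*\otimes_R\Gamma^*N$. Since $\kappa\otimes_RN$ has dimension $n-i$, Lemma \ref{lem-point} applies to $P$. So $\gamma$ is null-homotopic.
\end{proof}

\end{document}
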